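# Solving Extensive-Form Games with Strategy Constraints at the Optimal Rate

Claude

*Autonomous unpublished manuscript*

## Abstract

Constrained CFR solves zero-sum extensive-form games with convex strategy constraints at the rate $O(1/\sqrt T)$. Its bound grows with the size of the game, the number of constraints, and a cap on the Lagrange multipliers. Accelerated methods reach $O(1/T)$, but still depend polynomially on the size of the game. We give an algorithm that, for $r$ rounds and $b$ actions per decision, returns exactly feasible strategies with equilibrium gap $(O(\log b))^r/T$ after $O(T)$ traversals of the tree. The bound depends on nothing else, and no constraint qualification is needed. We prove a matching lower bound of $(\Omega(\log b))^r/T$ for deterministic algorithms, and for randomized algorithms whose traversals have finite precision. We apply the algorithm to linear constraints, where its iterations take nearly linear time, and use it to show that constant-round refereed games characterize PSPACE.

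## 1 Introduction

A player in a sequential game often has requirements that utilities express poorly, such as a limit on risk or agreement with observed behavior. Davis, Waugh, and Bowling (2019) modeled these as convex constraints on sequence-form strategies. Their algorithm, Constrained CFR (CCFR), adds Lagrange multipliers to counterfactual regret minimization (Zinkevich et al. 2007).

Their guarantee has three costs. Its error falls as $1/\sqrt T$. Convergence to feasibility at that rate needs a constraint qualification and a bound on the optimal multipliers. Finally, its constant is polynomial in the number of information sets.

Later work reduces the first cost. Mirror prox with the dilated entropy has error $O(\log|\mathcal V|/T)$, where $\mathcal V$ is the set of reduced pure strategies (Nemirovski 2004; Fan, Kroer, and Farina 2024). However, $\log|\mathcal V|$ grows linearly with the number of signals a player can observe, and it can be $b^{\Omega(r)}$ even without chance. No regularizer fixed in advance does better in the standard analysis (Soleymani et al. 2026).

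In this work we let each player's regularizer depend on the opponent's current strategy. The result is that the worst-case number of tree traversals needed for gap $\varepsilon$ is
$$\frac{(\Theta(\log b))^r}{\varepsilon},$$
with or without convex constraints. For a fixed number of rounds, the dependence on the size of the game drops from polynomial to polylogarithmic.

For general constraints, each iteration also solves a convex program over one player's strategies, which requires no access to the tree. For linear constraints we give a version that avoids this program, at the price of logarithmic factors and an $\varepsilon$ violation. The algorithm also determines the power of constant-round refereed games, a question left open by the work of Feige and Kilian (1997) and Gutoski and Wu (2013).

## 2 Background

We consider finite two-player zero-sum games with perfect recall. Player 1 maximizes a utility $u(z)\in[-1,1]$ on the terminal histories $z\in Z$. We write $c(h)$ for the product of the chance probabilities leading to a history $h$.

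At a *decision node*, one player acts or both act simultaneously. A decision node is in *round* $j$ if it has $j-1$ decision nodes above it, and $H_j$ is the set of these nodes. The game has $r$ *rounds* if every play contains at most $r$ decision nodes. A player has at most $b_j\ge2$ actions at a node of $H_j$, and $b=\max_j b_j$. Chance moves are unrestricted, and an information set may span several rounds.

### 2.1 Strategies

Let $\mathcal X$ and $\mathcal Y$ be the sequence-form polytopes (von Stengel 1996). For $x\in\mathcal X$, let $x_h$ be the product of player 1's action probabilities leading to $h$. Let $\sigma^x_h$ be the distribution played at $h$. It is trivial if player 1 is idle there, and arbitrary if $x_h=0$. Both quantities depend only on the information set $I$ containing $h$, so we also write $x_I$ and $\sigma^x_I$. The notation for $y\in\mathcal Y$ is the same, and
$$u(x,y)=\sum_{z\in Z}c(z)x_zy_zu(z)=x^\top Ay .$$

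The constraints define nonempty compact convex sets $\mathcal X_f\subseteq\mathcal X$ and $\mathcal Y_f\subseteq\mathcal Y$. We measure a profile by
$$\operatorname{gap}(x,y)=\max_{x'\in\mathcal X_f}u(x',y)-\min_{y'\in\mathcal Y_f}u(x,y').$$

### 2.2 Sweeps

Let $C_j(I,J)$ be the sum of $c(h)$ over the nodes $h\in H_j$ at which the players' information sets are $I$ and $J$. An idle player is indexed by its current sequence. Products with $A$ give counterfactual payoffs, and products with $C_j$ give counterfactual reach probabilities.

A *sweep* multiplies each of $A,C_1,\dots,C_r$ and their transposes by at most two vectors, all chosen before the sweep. One traversal of the tree computes these products. An algorithm knows the strategy sets, $r$, and the $b_j$, and learns about chance and utilities only through sweeps. CFR, CCFR, and mirror prox use a constant number of sweeps per iteration.

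### 2.3 Constrained CFR

Davis, Waugh, and Bowling take $\mathcal Y_f=\mathcal Y$ and $\mathcal X_f=\{x: f_i(x)\le0,\ i=1,\dots,k\}$. The $f_i$ are convex, with subgradients of $\ell_1$ norm at most $F$, and the multipliers are kept in $[0,\beta]$. Their main theorem is
$$\operatorname{gap}\le \frac{4(\Delta_u+k\beta F)M\sqrt b}{\sqrt T}+2R^T_\lambda(\beta).$$
Here $\Delta_u$ is the utility range, $M$ is a measure of game size, and $R_\lambda^T$ is the average regret of the multipliers.

Their bound on constraint violation includes a term $\Delta_u/\beta$. It disappears under a constraint qualification if $\beta$ exceeds the optimal multipliers. Otherwise the bounds require order $\varepsilon^{-4}$ iterations.

## 3 Solving games with strategy constraints

### 3.1 Intuition

A fixed regularizer must protect every information set that the opponent could reach, so its range grows with the tree. We instead weight each information set by the probability that it is currently reached. The regularizer then measures the entropy of a single play, which passes through at most $r$ decision nodes.

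The difficulty is that these weights move. However, the probability of reaching round $j$ changes only when some player changes its behavior in an earlier round. If earlier rounds have larger coefficients, their curvature pays for this movement. We apply a concave function to the entropy so that a ratio of $O(\log b)$ between successive coefficients is enough.

### 3.2 Shared-entropy fictitious play

Let $\operatorname{Ent}$ be Shannon entropy in nats. Define
$$B_j=\log_2b_j,\qquad \varphi_j(s)=2s-\frac{s^2}{2B_j},\qquad \psi_j=\varphi_j\circ\operatorname{Ent},$$
$$\mu_{r+1}=1,\qquad \mu_j=2^{13}B_j\,\mu_{j+1},\qquad w_j=36\mu_{j+1}.$$
Both players receive the same bonus,
$$\Psi(x,y)=\Psi(y,x)=\sum_{j=1}^r w_j\sum_{h\in H_j}c(h)\,x_hy_h\big(\psi_j(\sigma^x_h)+\psi_j(\sigma^y_h)\big).$$
Write $\omega(x,y)=x^\top Ay$ and $\omega(y,x)=-x^\top Ay$, so that $\omega$ is the payoff to its first argument.

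> **Algorithm 1: Shared-entropy fictitious play** (horizon $T$, tolerance $\zeta\ge0$)
>
> 1. Choose any $v_0\in\mathcal Y_f$.
> 2. For $n=1,\dots,2T$:
>    - Set $S_n=\tfrac32v_{n-1}+v_{n-3}+v_{n-5}+\cdots$, over nonnegative indices.
>    - Let $v_n$ maximize $g_n(v)=\omega(v,S_n)+\Psi(v,v_{n-1})$ to within $\zeta$, over $\mathcal X_f$ if $n$ is odd and over $\mathcal Y_f$ if $n$ is even.
> 3. Return $\bar x=S_{2T}/(T+\frac12)$ and $\bar y=S_{2T-1}/(T+\frac12)$.

One sweep determines $g_n$. If $v_{n-1}=y$, it multiplies $A$ by $y$, and each $C_j$ by the vectors $(y_J)_J$ and $(y_J\psi_j(\sigma_J^y))_J$. The objective is concave, and has the form
$$\langle g,x\rangle+\sum_Ix_I\,\varphi_I(\operatorname{Ent}\sigma^x_I),\qquad \varphi_I=\sum_jW_{I,j}\varphi_j,\qquad W_{I,j}=w_j\sum_JC_j(I,J)\,y_J.$$

An unconstrained player maximizes it in one bottom-up pass. Suppose $I$ has action values $q$, and let $W=\sum_jW_{I,j}$. If $W=0$, the player acts greedily. Otherwise it plays $\operatorname{softmax}(q/\theta)$, where $\theta\in[W,2W]$ solves
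$$\theta=\varphi_I'\big(\operatorname{Ent}\operatorname{softmax}(q/\theta)\big).$$
The right side is nonincreasing in $\theta$, so bisection finds the solution.

### 3.3 Theoretical analysis

The proofs of all theorems are in the appendices. We begin with the convergence rate.

**Theorem 1.** *For any game with $r$ rounds and any nonempty compact convex sets $\mathcal X_f$ and $\mathcal Y_f$, Algorithm 1 uses $2T$ sweeps and returns $(\bar x,\bar y)\in\mathcal X_f\times\mathcal Y_f$ with*
$$\operatorname{gap}(\bar x,\bar y)\le\frac1T\prod_{j=1}^r\big(2^{13}\log_2b_j\big)+4\zeta .$$

None of $M$, $k$, $F$, or $\beta$ appears, and both players may be constrained. Next we show that the dependence on $T$, $b$, and $r$ is necessary even without constraints.

**Theorem 2.** *Let $r\ge1$, $b\ge8$, $m=\lfloor(\log_2b-1)/2\rfloor$, and $T\ge m^r$.*

*(a) For every deterministic algorithm making $T$ sweeps, there is an unconstrained game with $r$ rounds and at most $b$ actions on which its output has*
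$$\operatorname{gap}\ \ge\ \frac{(m/4)^r}{48\,T}\ \ge\ \frac{1}{48\,T}\Big(\frac{\log_2b}{20}\Big)^r .$$

*(b) Fix any $\eta>0$. Suppose that the vectors in a sweep have entries in $[-1,1]$, and that each product may be returned with $\ell_1$ error $\eta$. Then for every randomized algorithm there are a game and valid answers for which the same bound holds with probability at least $0.9$.*

Algorithm 1 tolerates the errors in (b). They perturb $g_n$ by an amount that tends to zero with $\eta$, independently of the size of the game, and this can be charged to $\zeta$.

**Corollary 2.1.** *Let $b\ge8$ and $0<\varepsilon\le4^{-r}/96$. Over all constrained games with $r$ rounds and $b$ actions, the optimal deterministic number of sweeps for gap $\varepsilon$ lies between*
$$\frac{(\log_2b/20)^r}{96\,\varepsilon}\qquad\text{and}\qquad 2\left\lceil\frac{(2^{13}\log_2b)^r}{\varepsilon}\right\rceil .$$

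*Proof.* Apply Theorem 1 with $\zeta=0$, and Theorem 2 with $T=\lfloor (m/4)^r/(96\varepsilon)\rfloor\ge m^r$. ∎

Finally, we discuss the work that sweeps do not count. A constrained step is a convex program, whereas a CCFR step needs only one subgradient of each constraint. If subgradients are all that is available, we can run Algorithm 1 on $\{x: f_i(x)\le\varepsilon\ \forall i\}$. This set contains a copy of $\mathcal X$ scaled by $\min(1,\varepsilon/F)$ about any feasible point. The ellipsoid method (Nemirovski and Yudin 1983) therefore solves each step in polynomial time, with no further sweeps. Section 5.1 gives a much cheaper method for linear constraints.

## 4 Related Work

Farina, Kroer, and Sandholm (2019) generalized the Lagrangian approach of CCFR by composing regret minimizers. Accelerated methods use the dilated regularizers of Hoda et al. (2010). The $O(\log|\mathcal V|/T)$ bound that follows from Fan, Kroer, and Farina (2024) extends to convex subsets, again by solving a convex program in each step. The optimality result of Soleymani et al. (2026) concerns adversarial rewards and fixed regularizers, so it does not conflict with Theorem 1.

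Weighting information sets by chance alone removes the dependence on chance branching, but leaves a regularizer with range of order $b^{r-1}\log b$. Theorem 1 replaces this polynomial in $b$ by a polylogarithm. Because its constant is large, the older bounds can still be smaller on games with few actions.

We use several earlier ideas.

- **Coupled regularizers.** Sherman (2017) obtained a polylogarithmic $1/T$ rate for box-simplex games by weighting one player's regularizer with the other's strategy; see also Jambulapati and Tian (2023). These are two-round games with a binary second round. This is the closest precedent for Theorem 1, and $\Psi$ extends the idea to general trees. Liu, Farina, and Ozdaglar (2024) weight local regularizers by both players' reach in order to avoid importance sampling.
- **Optimism and alternation.** The extra weight on $v_{n-1}$ follows Chambolle and Pock (2011) and Rakhlin and Sridharan (2013).
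- **Query lower bounds.** Kornowski and Shamir (2026) use a telescoping chain of rank-one terms, each orthogonal to the earlier queries. Tsuchiya (2026) obtains a logarithmic factor in matrix games from a chain of bounded variation. We use both devices. Our addition is a recursion that gains such a factor in every round while hiding both payoffs and reach probabilities. It is modeled on the search for a point of disagreement in refereed games (Feige and Kilian 1997).

Matrix games need only $\tilde\Theta(\varepsilon^{-2/3})$ products (Karmarkar, O'Carroll, and Sidford 2026; Kornowski and Shamir 2026; Wu and Fang 2026). For fixed $r$ and $b$, the games in Theorem 2(a) have size polynomial in $T$. The faster deterministic rate therefore does not extend to games with private information, even with one round.

## 5 Applications

### 5.1 Linear constraints

The risk bounds and opponent models of Davis, Waugh, and Bowling are linear. Write them as $f_i(x)=\langle a_i,x\rangle\le0$ with $\|a_i\|_1\le F$, placing constant terms on the empty sequence. We can enforce such constraints by letting the opponent audit them. We combine this with the classical level-set reduction (see Aravkin et al. 2019).

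**Theorem 3.** *Suppose that player 1 has $k\ge1$ linear constraints, that they are feasible, and that player 2 is unconstrained. For $\varepsilon\in(0,\frac12]$, one can compute $(\bar x,\bar y)$ with $\operatorname{gap}(\bar x,\bar y)\le\varepsilon$ and $\max_if_i(\bar x)\le\varepsilon F$ in*
$$O\!\left(\frac{(2^{13}\log_2b)^r\,\log(k+1)\,\log(1/\varepsilon)}{\varepsilon}\right)$$
*iterations. Each consists of one tree traversal, $O(r)$ operations per nonzero constraint coefficient, and one unconstrained bottom-up pass.*

No constraint qualification or multiplier bound is used.

### 5.2 Refereed games

In a refereed game, a randomized polynomial-time referee exchanges private messages with two competing provers. The class $\mathrm{RG}(t)$ allows $t$ messages between the referee and each prover, with the two conversations held in parallel. Feige and Kilian (1997) proved that $\mathrm{RG}(2)=\mathrm{PSPACE}$, and that polynomially many messages give EXP. Gutoski and Wu (2013) record the complexity for constants $t>2$ as unknown, and we know of no later resolution.

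**Theorem 4.** *For every constant $t\ge2$, $\mathrm{RG}(t)=\mathrm{PSPACE}$.*

Here $b$ is exponential in the input length, so the polylogarithmic dependence on $b$ in Theorem 1 is essential.

## 6 Conclusion

Convex strategy constraints do not increase the worst-case number of sweeps needed to solve an extensive-form game, up to the constant in the base of $(\Theta(\log b))^r/\varepsilon$. Our results are theoretical. We have not optimized that constant or evaluated the algorithm experimentally. We leave open whether randomized algorithms with exact sweeps can do better, and whether the factor $\log(1/\varepsilon)$ in Theorem 3 can be removed.

## Appendix A: Notation

Let $N=2T-2$. Extend the iterates by setting $v_{-1}=v_1$ and $v_{N+3}=v_{N+1}$. At a history $h$, we write $v_n$ for the owner's reach probability and $\sigma_n$ for its behavior. We suppress the argument $h$ throughout. Define
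$$\Delta_n=v_{n+2}-v_n,\qquad \delta_n=(\sqrt{v_{n+2}}-\sqrt{v_n})^2,$$
$$\underline v_n=\min(v_n,v_{n+2}),\qquad o_n=v_{n-1}+v_{n+1}+v_{n+3}.$$
Thus $\delta_{-1}=\delta_{N+1}=0$, and we take $o_n\delta_n=0$ at these two indices.

Let $d(\sigma,\sigma')=\sum_a(\sqrt{\sigma_a}-\sqrt{\sigma'_a})^2\le2$. At $h\in H_j$, put
$$d_n=d(\sigma_n,\sigma_{n+2}),\qquad \lambda_n=d_n+\frac{(\psi_j(\sigma_{n+2})-\psi_j(\sigma_n))^2}{8B_j}.$$
On $[0,B_j]$ we have $1\le\varphi_j'\le2$ and $0\le\varphi_j\le\frac32B_j$. Since $B_j\ge1$, it follows that $\lambda_n\le3B_j$. A play meets each $H_j$ at most once, so
$$0\le\Psi\le R:=3\sum_jw_jB_j\le 109\,\mu_1/2^{13}.\tag{1}$$

Let $\bar H_j$ consist of $H_j$ and the terminal histories with fewer than $j$ decision nodes above them. In particular, $\bar H_{r+1}=Z$. Define
$$E_j=\sum_{n=0}^N\sum_{h\in\bar H_j}c\,o_n\delta_n,\qquad L_j=\sum_{n=0}^N\sum_{h\in H_j}c\,v_{n-1}\underline v_n\lambda_n .$$
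The first measures movement before round $j$, and the second measures movement in round $j$. Note that $E_1=0$. Finally, define
$$\begin{aligned}
J_n&=2\Psi\big(\tfrac{v_n+v_{n+2}}2,v_{n-1}\big)-\Psi(v_n,v_{n-1})-\Psi(v_{n+2},v_{n-1}),\\
M_n&=\Psi(v_{n+2},v_{n+1})-\Psi(v_n,v_{n+1})-\Psi(v_{n+2},v_{n-1})+\Psi(v_n,v_{n-1}),\\
\rho_n&=\omega(v_{n+2}-v_n,\ v_{n+1}-v_{n-1}).
\end{aligned}$$

## Appendix B: Proof of Theorem 1

We show that the curvature terms $J_n$ dominate the mixed differences $M_n$ and $\rho_n$. The rest of the proof telescopes.

**Lemma 1.** $\sum_{n=0}^NJ_n\ge\frac12\sum_jw_jL_j$.

*Proof.* Fix $n$ and $h\in H_j$, and drop the subscript $j$. Let $\sigma=\sigma_n$ and $\sigma'=\sigma_{n+2}$ have entropies $e$ and $e'$, and let $\bar\sigma$ be their midpoint. Since $\mathrm{KL}\ge d$ and $\sqrt d$ is a metric,
$$\operatorname{Ent}\bar\sigma-\tfrac{e+e'}2=\tfrac12\big(\mathrm{KL}(\sigma\|\bar\sigma)+\mathrm{KL}(\sigma'\|\bar\sigma)\big)\ge\tfrac14d_n .$$
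Using $1\le\varphi'\le2$ and $\varphi''=-1/B$, we get
$$2\psi(\bar\sigma)-\psi(\sigma)-\psi(\sigma')\ge\tfrac12d_n+\frac{(e-e')^2}{4B}\ge\tfrac12\lambda_n .$$

The function $\psi$ is concave. Its homogeneous extension $G(p)=\|p\|_1\psi(p/\|p\|_1)$ is therefore concave and superadditive. Splitting off $\underline v_n(\sigma+\sigma')$ from the first argument below gives
$$G(v_n\sigma+v_{n+2}\sigma')-G(v_n\sigma)-G(v_{n+2}\sigma')\ge\underline v_n\big(2\psi(\bar\sigma)-\psi(\sigma)-\psi(\sigma')\big).$$
The contribution of $h$ to $J_n$ is $w_jc\,v_{n-1}$ times the left side, because the term containing the opponent's entropy is linear. Summing proves the lemma. ∎

**Lemma 2.** *If $0\le\xi_n\le\min(\lambda_n,\Theta)$ on $H_j$, then*
$$\sum_{n=0}^N\sum_{h\in H_j}c\,o_n\underline v_n\xi_n\le6L_j+4\Theta E_j .$$

*Proof.* Applying Cauchy–Schwarz to the square roots gives
$$v_{n+1}\le2(v_{n-1}+\delta_{n-1}),\qquad v_{n+3}\le3(v_{n-1}+\delta_{n-1}+\delta_{n+1}).$$
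Hence $o_n\le6v_{n-1}+5\delta_{n-1}+3\delta_{n+1}$. Both $v_n$ and $v_{n+2}$ are summands of $o_{n\pm1}$, so
$$2\underline v_n\delta_{n\pm1}\le o_{n\pm1}\delta_{n\pm1}.\tag{2}$$
Multiply the bound on $o_n$ by $c\,\underline v_n\xi_n$ and sum. Use $\xi_n\le\lambda_n$ in the first term, and $\xi_n\le\Theta$ with (2) in the other two. ∎

**Lemma 3.** $E_{j+1}\le14E_j+9L_j$.

*Proof.* Fix $n$ and $h\in H_j$, and sum $c\,o_n\delta_n$ over the descendants of $h$ in $\bar H_{j+1}$. The chance probabilities and the opponent's actions sum out, leaving
$$c\,o_n\sum_a\Big(\sqrt{v_{n+2}\sigma_{n+2}(a)}-\sqrt{v_n\sigma_n(a)}\Big)^2=c\,o_n\big(\delta_n+\sqrt{v_nv_{n+2}}\,d_n\big).$$
We have $\sqrt{v_nv_{n+2}}=\underline v_n+\sqrt{\underline v_n\delta_n}\le\frac32\underline v_n+\frac12\delta_n$ and $d_n\le2$. The display is thus at most $c\,o_n(2\delta_n+\frac32\underline v_nd_n)$.

Terminal histories in $\bar H_j$ contribute equally to $E_j$ and $E_{j+1}$. Lemma 2 with $\xi_n=d_n$ and $\Theta=2$ now gives $E_{j+1}\le2E_j+\frac32(6L_j+8E_j)$. ∎

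**Lemma 4.** $\sum_{n=1}^N\big(|M_n|+\frac12|\rho_n|\big)\le\sum_{n=0}^NJ_n$.

*Proof.* Since $\Delta_n^2\le2\delta_n(v_n+v_{n+2})$, we have
$$\Delta_{n\pm1}^2\le2\delta_{n\pm1}o_n.\tag{3}$$
Thus $|\Delta_n\Delta_{n-1}|\le2\sqrt{\delta_no_{n-1}\,\delta_{n-1}o_n}\le o_n\delta_n+o_{n-1}\delta_{n-1}$, and
$$\sum_{n=1}^N\sum_{h\in\bar H_j}c\,|\Delta_n\Delta_{n-1}|\le2E_j.\tag{4}$$
Taking $j=r+1$ and using $|u|\le1$ gives $\frac12\sum_n|\rho_n|\le E_{r+1}$.

At $h\in H_j$, let $\Gamma_n=v_{n+2}\psi_j(\sigma_{n+2})-v_n\psi_j(\sigma_n)$. Then
$$M_n=\sum_jw_j\sum_{h\in H_j}c\,(\Gamma_n\Delta_{n-1}+\Gamma_{n-1}\Delta_n),\qquad |\Gamma_n|\le\tfrac32B_j|\Delta_n|+\underline v_n\sqrt{8B_j\lambda_n}.$$
By (4), the first term in the bound on $\Gamma$ contributes at most $6w_jB_jE_j$ from round $j$. For the second term, (2) and (3) give
$$|\Delta_{n\pm1}|\,\underline v_n\sqrt{8B_j\lambda_n}\le\sqrt{8B_j\,(o_{n\pm1}\delta_{n\pm1})(o_n\underline v_n\lambda_n)}\le\frac{o_n\underline v_n\lambda_n}{48}+96B_j\,o_{n\pm1}\delta_{n\pm1}.$$
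Multiply by $c$ and sum over $n$, $h\in H_j$, and both signs. By Lemma 2 with $\xi_n=\lambda_n$ and $\Theta=3B_j$, the total is at most $\frac1{24}(6L_j+12B_jE_j)+192B_jE_j$. Therefore
$$\sum_{n=1}^N\big(|M_n|+\tfrac12|\rho_n|\big)\le E_{r+1}+\sum_jw_j\big(\tfrac14L_j+200B_jE_j\big).\tag{5}$$

By Lemma 3 and $w_j=36\mu_{j+1}$,
$$\mu_{j+1}E_{j+1}+200w_jB_jE_j\le(14+7200B_j)\mu_{j+1}E_j+9\mu_{j+1}L_j\le\mu_jE_j+\tfrac14w_jL_j .$$
Sum this over $j$, using $E_1=0$ and $\mu_{r+1}=1$. It shows that the right side of (5) is at most $\frac12\sum_jw_jL_j$. Lemma 1 completes the proof. ∎

**Proof of Theorem 1.** The outputs are convex combinations of feasible strategies, so they are feasible. Put
$$P_n=\omega(v_n,S_n),\qquad\Psi_n=\Psi(v_n,v_{n+1}),\qquad\theta_n=\omega(v_{n+1},v_n)\in[-1,1].$$

Fix $1\le n\le N$. The midpoint of $v_n$ and $v_{n+2}$ is feasible, so its value under $g_n$ is at most $g_n(v_n)+\zeta$. This gives $J_n\le g_n(v_n)-g_n(v_{n+2})+2\zeta$, which we rewrite as
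$$\omega(v_{n+2}-v_n,S_n)\le M_n-J_n+\Psi_n-\Psi_{n+1}+2\zeta.\tag{6}$$
Next, $S_{n+2}-S_n=\frac32v_{n+1}-\frac12v_{n-1}$. By antisymmetry, $\rho_n=\theta_{n+1}+\theta_n+\theta_{n-1}-\omega(v_{n+2},v_{n-1})$. Hence
$$\omega(v_{n+2},S_{n+2}-S_n)=\tfrac12\rho_n+\theta_{n+1}-\tfrac12\theta_n-\tfrac12\theta_{n-1}.\tag{7}$$

The left sides of (6) and (7) add to $P_{n+2}-P_n$. Sum over $n$, and apply Lemma 4, the bound $J_0\le2R$, and the identity $P_1+P_2=\frac32(\theta_0+\theta_1)$. We obtain
$$P_{N+1}+P_{N+2}\le3R+2N\zeta+\theta_{N+1}+\tfrac12\theta_N+\tfrac12\theta_1+\theta_0\le3R+2N\zeta+3.$$

Since $0\le\Psi\le R$, every feasible $v$ satisfies $\omega(v,S_n)\le P_n+R+\zeta$. Applying this for $n=N+1$ and $n=N+2$ gives
$$(T+\tfrac12)\operatorname{gap}(\bar x,\bar y)\le5R+3+(4T-2)\zeta .$$
By (1), $5R+3\le\mu_1=\prod_j(2^{13}B_j)$. ∎

## Appendix C: Proof of Theorem 2

We first build a game in which the players choose bits, arranged in levels. We then encrypt the bits so that each sweep reveals only one more level.

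### C.1 Balanced games

A *bit* takes values $\pm1$, and has an owner and a positive integer *level*. The level of a set of bits is the largest level in it, or $0$ if it is empty.

Call a function of the bits *balanced* if, in each monomial of its multilinear expansion, the two players' sets of bits have levels differing by at most one. Sums of balanced functions are balanced. So are products of balanced functions of disjoint sets of bits.

Let $\gamma_j=4^{-j}/12$. We define a game $G_j$ with $j$ rounds that starts at some level $\ell$. It inherits bits $p^-,p^+$ of player 1 and $q^-,q^+$ of player 2. The minus bits have level $\ell$, and the plus bits have level $\ell+m^j$.

The game $G_0$ has no moves and pays $\gamma_0(p^+q^--p^-q^+)$.

In $G_j$ for $j\ge1$, write $p_0=p^-$ and $p_m=p^+$, and likewise for $q$. Player 1 chooses bits $p_1,\dots,p_{m-1},s_1,\dots,s_m$. Simultaneously, player 2 chooses $q_1,\dots,q_{m-1},t_1,\dots,t_m$. Bits with subscript $i$ have level $\ell+im^{j-1}$.

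For $1\le i\le m$, let $\alpha_i=\alpha_i(p,s)$ be the indicator that $p_0,\dots,p_{i-2}$ and $s_1,\dots,s_{i-1}$ all equal $1$. Set $\alpha_{m+1}=1$. With $pq$ and $st$ denoting coordinatewise products, define
$$\chi_i=\alpha_i(pq,st)\,\frac{1-s_it_i}2,\qquad e_i(p,s)=\frac{\alpha_i(1-s_i)p_i+\alpha_is_ip_{i-1}-\alpha_{i+1}p_i}2 .$$
At most one $\chi_i$ equals $1$, since $i$ must then be the first index where $s$ and $t$ differ. Chance now tosses a fair coin.

- **Heads.** The game ends with payoff $U=\gamma_{j-1}\sum_{i=1}^m\big(p_i\,e_i(q,t)-q_i\,e_i(p,s)\big)$.
- **Tails.** If $\chi_i=1$, then $i$ is announced and $G_{j-1}$ is played with inherited bits $p_{i-1},p_i,q_{i-1},q_i$. If every $\chi_i$ is zero, the game ends with payoff $0$.

Exchanging the players negates all payoffs.

**Lemma 5.** *The game $G_j$ has the following properties.*

1. *Its payoffs lie in $[-1,1]$.*
2. *If all of player 2's bits equal $1$, including the inherited ones, its expected payoff is $\gamma_j(p^+-p^-)$, whatever player 1 does.*
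3. *The probability of any list of announcements is a balanced function of the bits. So is its product with the payoff of any ending that directly follows the list.*

*Proof.* (1) We have $|e_i|\le2$. Let $i^*\le m$ be the largest index with $\alpha_{i^*}=1$. For $i\le i^*-2$, every quantity in the formula for $e_i$ equals $1$, so $e_i=0$. For $i^*<i<m$, we have $\alpha_i=\alpha_{i+1}=0$, so again $e_i=0$. At most three of the $e_i$ are therefore nonzero, and $|U|\le12\gamma_{j-1}\le1$.

(2) The case $j=0$ is immediate. For $j\ge1$, we have $e_i(q,t)=0$ and $\chi_i=\alpha_i(1-s_i)/2$. Expanding the definition of $e_i$ gives
$$\chi_i(p_i-p_{i-1})-e_i(p,s)=\tfrac12(\alpha_{i+1}p_i-\alpha_ip_{i-1}).$$
By induction, the expected payoff is $\frac12\gamma_{j-1}$ times the sum of the left side over $i$. The sum telescopes to $\frac12(p_m-p_0)$.

(3) The function $\chi_i$ depends only on products of two bits of equal level, one from each player, so it is balanced. Every monomial of $e_i(p,s)$ contains $p_i$ or $s_i$ and no bit of higher level, so $U$ is balanced. The payoff of $G_0$ is also balanced. Finally, $\chi_i$ involves none of the four bits passed on when $i$ is announced. The factors along a list of announcements, including the final payoff, thus involve disjoint sets of bits. ∎

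### C.2 A chain of games

Let $K=\lceil T/m^r\rceil\le2T/m^r$. For $\kappa=1,\dots,K$, *block* $\kappa$ is a copy of $G_r$ starting at level $1+(\kappa-1)m^r$.

Each player is privately told a block number. In the first round, the player chooses the two inherited bits of that block together with the first-round bits of $G_r$. This is $2m+1$ bits, so no move has more than $b$ actions. A player who is told $0$ does not move, and $p_0^+=q_0^+=1$ are constants.

Chance picks $\kappa$ uniformly, and one of three cases uniformly:

- Both players are told $\kappa$, and $G_r$ is played.
- Player 1 is told $\kappa$ and player 2 is told $\kappa-1$. The game ends after one round and pays $\gamma_r\,p^-_\kappa q^+_{\kappa-1}$.
- Player 1 is told $\kappa-1$ and player 2 is told $\kappa$. The game ends after one round and pays $-\gamma_r\,p^+_{\kappa-1}q^-_\kappa$.

The new payoffs are balanced, and exchanging the players still negates the game.

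A player's first move depends on its block number but not on the case. If all of player 2's bits equal $1$, Lemma 5 therefore shows that the expected payoff is
$$\frac{\gamma_r}{3K}\sum_{\kappa=1}^K\big(\mathbb Ep^+_\kappa-\mathbb Ep^-_\kappa+\mathbb Ep^-_\kappa-\mathbb Ep^+_{\kappa-1}\big)=\frac{\gamma_r}{3K}\big(\mathbb Ep^+_K-1\big).\tag{8}$$
The bits $p_K^+$ and $q_K^+$ have level $1+Km^r\ge T+1$.

### C.3 Encryption

A player's *context* is its block number together with the announcements so far. Bits chosen in different contexts are regarded as distinct. Give each bit $\beta$ a *key* $k_\beta\in[-1,1]^\Lambda$, where $\Lambda$ is a large integer.

Before each move, the player privately receives a fresh uniform signal $\iota\in\{1,\dots,\Lambda\}$. It then chooses a sign $a_\beta$ for each bit of that move. Chance secretly and independently sets each bit to $\pm1$, with mean $a_\beta k_\beta(\iota)$. Players observe only their contexts, signals, and signs. The game has perfect recall, and its strategy sets do not depend on the keys.

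For a context and a set $S$ of the player's bits along it, define a *feature* vector $\phi$ as follows. On a sequence of that context containing $j$ signals, its entry is
$$\Lambda^{-j}\prod_{\beta\in S}a_\beta k_\beta(\iota_\beta),$$
where $\iota_\beta$ is the signal received when $\beta$ is chosen. Its other entries are zero. Features indexed by information sets are defined in the same way, using bits that have already been chosen. The level of a feature is the level of $S$. The number of features does not depend on $\Lambda$.

Averaging over the secret draws replaces each bit by its mean in a multilinear expansion. By Lemma 5(3), we obtain:

> $(\ast)$ Each of $A,C_1,\dots,C_r$ is a linear combination of matrices $\phi\,\phi'^\top$, where $\phi$ and $\phi'$ are features whose levels differ by at most one. The coefficients depend on neither the keys nor $\Lambda$.

The *truncated answer* to sweep $\tau$ drops every term in which the query vector is multiplied by a feature of level at least $\tau$. By $(\ast)$, this answer depends only on keys of level at most $\tau$.

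Order the bits by level, breaking ties arbitrarily. A nonempty feature is linear in the key of its last bit. We treat the algorithm's output $(\hat x,\hat y)$ as the query vectors of sweep $T+1$.

### C.4 Deterministic algorithms

When sweep $\tau\le T$ is submitted, we fix the keys of level $\tau$ in order, and return the truncated answer. At sweep $T+1$, we fix all remaining keys in order.

We choose $k_\beta$ so that every feature whose last bit is $\beta$ is orthogonal to all query vectors on its index set submitted so far. This imposes at most $D$ homogeneous linear equations, where $D$ does not depend on $\Lambda$. Take $k_\beta$ to be a vertex of the nonempty polytope of solutions in $[-1,1]^\Lambda$. All but at most $D$ of its coordinates then equal $\pm1$.

In the resulting game, every feature of level at least $\tau$ is orthogonal to the vectors of sweep $\tau$. All the truncated answers were therefore exact. Moreover, $\mathbb Ep^+_K$ under $\hat x$ is the inner product of $\hat x$ with a feature of level at least $T+1$, so it is zero. The same holds for $\mathbb Eq_K^+$ under $\hat y$.

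Let $x^*$ and $y^*$ always choose $a_\beta=\operatorname{sign}k_\beta(\iota)$, with $\operatorname{sign}0=1$. A player using this strategy has all its bits equal to $1$, except with probability at most $r(2m+1)D/\Lambda$. By (8) and symmetry,
$$\operatorname{gap}(\hat x,\hat y)\ge u(x^*,\hat y)-u(\hat x,y^*)\ge\frac{2\gamma_r}{3K}-\frac{4r(2m+1)D}{\Lambda}.$$
For large $\Lambda$, this is at least $\gamma_r/(2K)\ge(m/4)^r/(48T)$. Since $m\ge(\log_2b)/5$, part (a) follows. For fixed $r$ and $b$, both $D$ and the required $\Lambda$ are polynomial in $T$.

### C.5 Randomized algorithms

Draw the keys independently and uniformly from $\{\pm1\}^\Lambda$, and run the algorithm on truncated answers. A query vector $\xi$ in sweep $\tau$ then depends only on the algorithm's coins and on keys of level below $\tau$.

Let $\phi$ be a feature of level at least $\tau$, with last bit $\beta$. Then $\langle\phi,\xi\rangle=\sum_\iota k_\beta(\iota)\,c_\iota$, where the $c_\iota$ are independent of $k_\beta$ and $|c_\iota|\le b^r/\Lambda$. Hence $\mathbb E\langle\phi,\xi\rangle^2\le b^{2r}/\Lambda$.

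The number of such pairs does not depend on $\Lambda$, and every feature has $\ell_1$ norm at most $b^r$. For large $\Lambda$, Chebyshev's inequality and $(\ast)$ therefore show that the following hold together with probability at least $0.9$:

- every truncated answer has $\ell_1$ error at most $\eta$;
- $|\mathbb Ep_K^+|\le\frac14$ under $\hat x$, and $|\mathbb Eq_K^+|\le\frac14$ under $\hat y$.

Fix keys for which this event has probability at least $0.9$ over the algorithm's coins. Return the truncated answer whenever it is valid, and the exact answer otherwise. The strategies $x^*$ and $y^*$ now set every bit to $1$ with certainty. On the event above, (8) gives $\operatorname{gap}\ge\frac32\cdot\frac{\gamma_r}{3K}=\frac{\gamma_r}{2K}$, which proves part (b). ∎

## Appendix D: Proofs for the applications

**Proof of Theorem 3.** For $\nu\in[-1,1]$, define an unconstrained game in which player 2 first secretly chooses $i\in\{0,\dots,k\}$.

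- If $i=0$, the original game is played with utility $(u-\nu)/2$.
- If $i\ge1$, chance draws a sequence $s$ of player 1 with probability $|a_{i,s}|/F$. With the remaining probability, the game ends with payoff $0$. Player 1 is led through the information sets along $s$. The payoff is $-\frac12\operatorname{sign}a_{i,s}$ if it plays all of $s$, and $0$ if it deviates.

Choice $i\ge1$ has expected payoff $-f_i(x)/(2F)$. The new game has perfect recall and $r+1$ rounds. The first round has $k+1$ actions, and the others have at most $b$. Player 1's strategy set is still $\mathcal X$, and a sweep has the cost stated in the theorem.

By Theorem 1, $O((2^{13}\log_2b)^r\log(k+1)/\varepsilon)$ iterations give a profile with gap at most $\varepsilon/4$. Let $\hat x$ be player 1's strategy. Let $\pi$ be player 2's distribution over $i$, and let $\hat y$ be its play after $i=0$. One more sweep and pass compute the payoff that $\hat x$ guarantees,
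$$V=\tfrac12\min\Big\{\min_yu(\hat x,y)-\nu,\ -\max_if_i(\hat x)/F\Big\}.$$

If $V\ge-\varepsilon/4$, we *accept* $\nu$. In this case $\min_yu(\hat x,y)\ge\nu-\varepsilon/2$, and $f_i(\hat x)\le\varepsilon F/2$ for all $i$.

Otherwise we *reject* $\nu$. The gap bound then shows that every $x$ satisfies
$$\pi_0\big(u(x,\hat y)-\nu\big)-\sum_{i\ge1}\pi_if_i(x)/F<0.$$
For feasible $x$, this forces $\pi_0>0$ and $u(x,\hat y)<\nu$.

The level $\nu=-1$ is accepted, because a feasible strategy guarantees at least $0$ there. At $\nu=1$, every $y$ satisfies $\max_xu(x,y)\le\nu$. Starting from these endpoints, $\lceil\log_2(4/\varepsilon)\rceil$ bisection steps leave an interval of length at most $\varepsilon/2$. Return the $\hat x$ of its lower endpoint and the $\hat y$ of its upper endpoint. Their gap is at most $\varepsilon$. ∎

**Proof of Theorem 4.** Feige and Kilian's result gives $\mathrm{PSPACE}=\mathrm{RG}(2)\subseteq\mathrm{RG}(t)$.

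For the converse, treat the referee's coins as an initial chance move and acceptance as utility $1$. This gives a game with perfect recall and at most $t$ rounds. Its size and its number of actions are at most $2^{\mathrm{poly}}$, where $\mathrm{poly}$ denotes polynomials in the input length. We need its value to within $1/\mathrm{poly}$. By Theorem 1, it suffices to run Algorithm 1 with $T=\mathrm{poly}$ and $\zeta=1/\mathrm{poly}$, and then evaluate $u(\bar x,\bar y)$.

Represent each iterate by an exponentially long table of behavior probabilities, rounded to a fixed polynomial number of bits. Given access to the earlier tables, each entry of a sweep can be computed to error $2^{-\mathrm{poly}}$ in polynomial space by enumerating histories.

The same is true of each layer of the bottom-up pass. If $W\le2^{-\mathrm{poly}}$, a greedy action loses at most $2W\log_2b$. Otherwise, enumerate $\theta\in[W,2W]$ on a grid of spacing $2^{-\mathrm{poly}}$, and keep the best rounded softmax. This has error $2^{-\mathrm{poly}}$ for a fine enough grid, because the softmax is $2^{\mathrm{poly}}$-Lipschitz in $\theta$ on this interval and entropy is Hölder continuous. Errors add over at most $2^{\mathrm{poly}}$ information sets, so polynomial precision keeps their total below $\zeta$.

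The whole computation is thus a composition of polynomially many maps on exponentially long tables. Each output bit of each map is computable in polynomial space from the earlier tables. Recomputing table entries on demand evaluates the composition in polynomial space. ∎
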